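# Exact growth rates for automorphisms of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let φ be any automorphism of any right-angled Artin group. We prove that, under iteration of φ, the word length and the conjugacy length of every nontrivial element grow like $n^\nu\lambda^n$, and that only finitely many pairs $(\nu,\lambda)$ occur. The proof extends the restriction and projection method of Charney and Vogtmann from automorphisms to their orbits.

## 1. Introduction

Write $|g|$ for word length and $\|g\|$ for the least length of a conjugate of $g$. Write $a_n\asymp b_n$ if $a_n/b_n$ is bounded above and below by positive constants for large $n$. The growth problem asks for the $\asymp$-classes of $|\varphi^n(g)|$ and $\|\varphi^n(g)\|$.

**Previous results.** For free abelian groups, Jordan form shows that an automorphism has finitely many growth rates, all of the form $n^\nu\lambda^n$. Levitt [Le] proved the same for free groups. Coulon, Hilion, Horbez and Levitt [CHHL] proved it for toral relatively hyperbolic groups. Among right-angled Artin groups (RAAGs), this covers the free products of free abelian groups.

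For general RAAGs the best results are due to Fioravanti [Fi1], who works with the larger class of special groups.

* For an arbitrary automorphism, $\sup_g\limsup_n\|\varphi^n(g)\|^{1/n}$ is a weak Perron number. If it equals 1, growth is at most polynomial.
* For an *untwisted* automorphism, each conjugacy class either has one of finitely many rates $n^\nu\lambda^n$ with $\lambda>1$, or grows at most polynomially.

Here a *weak Perron number* is a real algebraic integer $\lambda\ge1$ whose Galois conjugates have modulus at most $\lambda$. As [Fi1] points out, these results do not determine growth rates under general automorphisms. Even for untwisted automorphisms, they leave open whether the polynomially bounded rates are exactly polynomial, and whether there are finitely many of them. We settle the problem for all RAAGs.

**Theorem A.** *Let $\Gamma$ be a finite simplicial graph with $|\Gamma|$ vertices, and let $\varphi\in\mathrm{Aut}(A_\Gamma)$. There is a finite set $\Sigma$ of weak Perron numbers such that each of the following sequences is $\asymp n^\nu\lambda^n$ for some $\lambda\in\Sigma$ and some integer $0\le\nu\le2|\Gamma|$:*

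1. *$|\varphi^n(g)|$, for any $g\ne1$;*
2. *$\|\varphi^n(g)\|$, for any $g\neq1$;*
3. *$1+|w_n|$, where $w_{n+1}=a\,\varphi(w_n)\,b$ and $w_0,a,b\in A_\Gamma$ are arbitrary.*

In particular, the growth rates of φ form a finite totally ordered set, and the limits $\lim|\varphi^n(g)|^{1/n}$ and $\lim\|\varphi^n(g)\|^{1/n}$ exist. This answers the corresponding questions of [Fi2, §2.1] for RAAGs. In the language of [CHHL], every automorphism of a RAAG has total PolExp growth.

**Method.** Charney and Vogtmann [CV] study $\mathrm{Out}(A_\Gamma)$ by restricting to invariant stars, projecting to links, and inducting on the graph. We apply this scheme to orbits. The nearest-point projection of an orbit to an invariant subgroup need not be an orbit. We therefore introduce a larger class of *regular* sequences and prove that it is closed under such projections. Lengths are then sums of lengths of projections, so cancellation causes no difficulty.

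The sequences in (3), and their description in the mapping torus, come from [CHHL]. Invariant splittings for untwisted automorphisms were found in [Fi3]; Lemma 5.1 provides splittings that allow twists too. Section 6 adapts the analysis of Nielsen paths in [BH], the limit tree of [GJLL], and the idea of a limit pretree [Mu]. The substantial results that we quote are the Laurence–Servatius generating set and the existence of irreducible train tracks for free products.

## 2. Preliminaries

### Standard cosets

Let $A=A_\Gamma$, with its standard word metric $d$. We identify sets of vertices with induced subgraphs, and $\operatorname{lk}\Delta$ is the set of vertices adjacent to every vertex of $\Delta$. A *standard coset* is a set $Y=gA_\Delta$. Its stabiliser $P(Y)=gA_\Delta g^{-1}$ is a *parabolic subgroup*. We use the following standard facts.

**(S1)** The Cayley graph is the 1-skeleton of a CAT(0) cube complex, and standard cosets are convex. Disjoint convex sets are separated by a hyperplane. The nearest-point projection $\pi_Y$ is 1-Lipschitz, and $\pi_Y(g)$ lies on a geodesic from $g$ to any given point of $Y$. The number
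$$d_Y(g,h):=d(\pi_Yg,\pi_Yh)$$
counts the hyperplanes that cross $Y$ and separate $g$ from $h$. The projection $\pi_\Delta(g)$ to $A_\Delta$ is the longest prefix of $g$ lying in $A_\Delta$.

**(S2)** The normaliser of $A_\Theta$ is $A_\Theta\times A_{\operatorname{lk}\Theta}$ [CCV, Proposition 2.2].

**(S3)** If $Y'$ is a coset of $A_{\Delta'}$, then $\pi_\Delta(Y')=uA_\Theta$ and $A_\Delta\cap P(Y')=uA_\Theta u^{-1}$ for some $u\in A_\Delta$ and $\Theta\subseteq\Delta\cap\Delta'$.

Indeed, write $Y'=umA_{\Delta'}$ with $m$ shortest in its double coset. Then $\pi_\Delta(my)=\pi_\Theta(y)$ for $y\in A_{\Delta'}$, where $\Theta$ consists of the vertices of $\Delta\cap\Delta'$ adjacent to all letters of $m$. Both assertions follow.

Thus intersections of parabolic subgroups are parabolic, and chains of parabolic subgroups have bounded length. If $P(Y)\cap P(Y')=1$, then $\pi_Y(Y')$ is a point.

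**(S4)** The hyperplane dual to an edge $(g,gs)$ crosses $Y$ if and only if $gsg^{-1}\in P(Y)$.

**(S5)** We have $\|g\|=\lim_s|g^s|/s$. Since $A_\Delta$ is a retract, both lengths of its elements can be computed in $A_\Delta$.

Inversions, transvections $w\mapsto wx$ with $\operatorname{lk}w\subseteq\operatorname{st}x$, and partial conjugations generate a finite-index subgroup $\mathrm{Aut}^0(A)$ of $\mathrm{Aut}(A)$ [La, Se].

### Types of sequences

A nonnegative sequence $a$ has *type* $(\nu,\lambda)$ if, for some $w\geq 0$,
$$1+a_n+\dots+a_{n+w}\asymp n^\nu\lambda^n .$$
We sum over a window because a coordinate of a linear recurrence can oscillate. Types are ordered by speed of growth. The following properties are elementary.

**(T1)** The type depends only on the $\asymp$-class of $1+a_n$ and is unchanged by shifts. A finite sum of sequences with types has the largest of these types.

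**(T2)** If each subsequence $(a_{km+j})_m$, $0\le j<k$, has a type, and the largest is $(\nu,\lambda^k)$, then $a$ has type $(\nu,\lambda)$.

**(T3)** If $a$ has type $(\nu,\mu)$ and $\lambda\ge1$, then $\sum_{i\le n}\lambda^{n-i}(1+a_i)$ is $\asymp\lambda^n$, $n^{\nu+1}\lambda^n$ or $n^\nu\mu^n$, according as $\mu<\lambda$, $\mu=\lambda$ or $\mu>\lambda$.

**(T4)** Let $\chi\in\mathbb Z[X]$ be monic and nonconstant. Call a sequence $z$ in $\mathbb Z^r$ *χ-recurrent* if it satisfies the linear recurrence with characteristic polynomial χ. Then $|z_n|$ has a type $(\nu,\lambda)$ with $\nu<\deg\chi$. The number λ is 1 or the largest modulus of a root of a monic integer divisor of χ.

For (T4), apply Jordan form to the vector $(z_n,\dots,z_{n+\deg\chi-1})$. The number λ is weak Perron, as one sees by writing $\lambda^2=\mu\bar\mu$ for a root μ of largest modulus. Positive $k$-th roots of weak Perron numbers are weak Perron.

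## 3. The inductive statement

Fix $\varphi\in\mathrm{Aut}(A)$. Fix also a monic $\chi\in\mathbb Z[X]$ divisible by $(X-1)$ times the characteristic polynomial of φ on the abelianisation. We use the same χ for other representatives of the outer class, for restrictions to standard subgroups, and for induced automorphisms of quotients by direct factors. For $\varphi^k$ we use the polynomial $\chi_k$ whose roots are the $k$-th powers of those of χ, with multiplicity. Put $\varphi_e(g)=e^{-1}\varphi(g)e$.

**Definition.**

* A *strand* with *step* $e$ is a sequence in $A$ satisfying $x_{n+1}=\varphi(x_n)e$.
* A *family* is a sequence of cosets $Y_n=x_nA_\Delta$, where $x$ is a strand whose step satisfies $\varphi_e(A_\Delta)=A_\Delta$. This condition is equivalent to $P(Y_n)=\varphi^n(P(Y_0))$ for all $n$. The family is *proper* if $\emptyset\ne\Delta\ne\Gamma$.
* A sequence is *basic* if it equals $x_nz_n$, where $x_nA_K$ is a family, $K$ is a possibly empty clique, and $z_n\in A_K$ is χ-recurrent.
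* A sequence $p$ is *regular* if, for some $k\ge1$, each subsequence $(p_{km+j})_m$ is at bounded distance from a basic sequence for $\varphi^k$.
* A sequence $p$ is *regular in* the family $Y_n=x_nA_\Delta$ if $x_n^{-1}p_n$ is a regular sequence in $A_\Delta$ for $\varphi_e|_{A_\Delta}$.

The image of a strand in the abelianisation is χ-recurrent. The factors $z_n$ are needed already for $\varphi(u,v)=(Bu+v,Bv)$ on $\mathbb Z^2\times\mathbb Z^2$, with $B$ hyperbolic. There the first coordinate of an orbit can grow faster than every strand of $B$.

We use two operations throughout.

*Changing frame.* If $x$ is a strand with step $e$, left multiplication by $x_n^{-1}$ identifies the strands, families and regular sequences of φ with those of $\varphi_e$. Thus we may assume that a given family is the constant family $A_\Delta$, with $\varphi(A_\Delta)=A_\Delta$. It also follows that regularity in $Y$ does not depend on the strand describing $Y$. Strands lying in $Y$ are regular in $Y$, and sequences regular in $Y$ are regular.

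*Passing to residue classes.* This means replacing φ by $\varphi^k$ and each sequence by its subsequence indexed by $km+j$, treating each $j$ separately. It preserves all the notions above. Regularity can be checked on residue classes.

**Theorem B.** *For all $\Gamma$, φ and χ as above:*

**(a)** *If $p$ is regular and $Y$ is a family, then $\pi_Yp:=(\pi_{Y_n}p_n)_n$ is regular in $Y$.*

**(b)** *There is a finite set Σ of weak Perron numbers such that, for all regular $p,q$ and all $g\in A$, the sequences $d(p_n,q_n)$ and $\|\varphi^n(g)\|$ have types $(\nu,\lambda)$ with $\lambda\in\Sigma$ and $\nu<\deg\chi+|\Gamma|$.*

*Theorem B implies Theorem A.* Take χ of degree $|\Gamma|+1$. In (3) we have $w_n=x_n^{-1}y_n$ for strands with steps $a^{-1}$ and $b$, and (1) is a special case of (3). Each sequence in Theorem A changes by a bounded factor when $n$ increases by 1. Hence it is $\asymp$ its window sums. ∎

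We prove Theorem B by induction on $|\Gamma|$. If $A$ is abelian, the basic sequences are exactly the χ-recurrent ones. Then (a) is clear, and (b) follows from (T2) and (T4). **From now on $A$ is nonabelian, and Theorem B holds for all graphs with fewer vertices.**

The theorem depends only on the outer class of φ, and by (T2) it suffices to prove it for a power. So we may assume:

> (∗) $\varphi\in\mathrm{Aut}^0(A)$, and every φ-periodic conjugacy class of parabolic subgroups is fixed by φ.

### Inherited types

For an automorphism ψ of a smaller RAAG, let $\Sigma(\psi)$ be the set of numbers λ that actually occur in (b). Then $\Sigma(\psi^k)\subseteq\{\lambda^k:\lambda\in\Sigma(\psi)\}$. For conjugacy lengths this is clear. For distances, repeating each term of a $\psi^k$-regular sequence $k$ times gives a ψ-regular sequence, and (T2) applies.

Let $\Sigma_<$ consist of all numbers $\lambda^{1/k}$ with $\lambda\in\Sigma(\psi)$, where ψ is the restriction of a representative of the outer class of $\varphi^k$ to an invariant subgroup $A_\Delta\neq A$. For fixed Δ, the possible $k$ are the multiples of a least one. By (S2), $k$ determines the outer class of ψ. Hence $\Sigma_<$ is finite.

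Call a type $(\nu,\lambda)$ *inherited* if $\lambda\in\Sigma_<$ and $\nu<\deg\chi+|\Gamma|-1$. By (T2), having inherited type can be checked on residue classes, whatever the modulus. By induction, the following sequences have inherited type:

* $d(p_n,q_n)$, when $p$ and $q$ are regular in the same proper family;
* $\|\varphi^n(g)\|$, when $g$ lies in a proper parabolic subgroup with periodic conjugacy class.

### The mapping torus

Let $M=A\rtimes\langle t\rangle$, where $tgt^{-1}=\varphi(g)$. For $\beta\in At^{-1}$, the sequence $x^\beta_n=t^n\beta^n$ is a strand. Every strand has the form $x_n^\beta x_0$, so it is at bounded distance from some $x^\beta$. Passing to the class $j$ modulo $k$ replaces β by $t^j\beta^kt^{-j}$.

**Lemma 3.1.** *Let $\beta,\beta'\in At^{-1}$.*

1. *If β and β′ commute, then $d(x_n^\beta,x_n^{\beta'})$ has type $(0,1)$ or $(1,1)$.*
2. *Suppose $\langle\beta,\beta'\rangle$ acts on a simplicial tree, with β and β′ hyperbolic and having the same attracting end. If no nontrivial element of $A\cap\langle\beta,\beta'\rangle$ fixes a ray to this end, then β and β′ commute.*

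*Proof.* In (1) the distance is $|c^n|$ with $c=\beta^{-1}\beta'\in A$. In (2) the commutator lies in $A$ and fixes a ray to the end. ∎

## 4. Restriction and projection

**Lemma 4.1.** *Suppose $A=Q\times Q'$ with $Q,Q'$ standard and $\varphi(Q)=Q$. Let $\psi=\varphi|_Q$, and let ψ′ be the induced automorphism of $Q'=A/Q$. A sequence in $A$ is regular if and only if its two coordinates are regular for ψ and ψ′.*

*Proof.* Let $A_C$ be the centre of $Q$. Then $\varphi(u,w)=(\psi(u)h(w),\psi'(w))$ for a homomorphism $h:Q'\to A_C$.

Let $(u_n,w_n)$ be a strand with step $(e,e')$. Then $w$ is a ψ′-strand. Let $u'$ be the ψ-strand with step $e$ and $u'_0=u_0$. Inductively $u_n=u_n'c_n$ with $c_n\in A_C$, and abelianising shows that $c$ is χ-recurrent. Every pair of strands $u',w$ arises in this way.

Suppose $(u_n,w_n)z_n$ is basic with clique $K$. Write $A_K=A_{K_1}\times A_{K_2}$ and $z=(z^1,z^2)$ according to the two factors. Then $\psi_e$ preserves $A_{K_1\cup C}$ and $\psi'_{e'}$ preserves $A_{K_2}$. So the coordinates $u_n'c_nz_n^1$ and $w_nz_n^2$ are basic.

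Conversely, suppose $u_n'z^1_n$ and $w_nz^2_n$ are basic with cliques $K_1$ and $K_2$. Then $\varphi_{(e,e')}$ preserves the abelian group $A_{K_1\cup C\cup K_2}$. The pair equals $(u_n,w_n)\,c_n^{-1}z_n^1z_n^2$, so it is basic. Passing to residue classes finishes the proof. ∎

This lemma does not use the induction hypothesis or (∗).

**Proposition 4.2.** *Theorem B holds if Γ is a join of two nonempty graphs.*

*Proof.* If $A$ has nontrivial centre, write $A=Q\times Q'$ with $Q$ the centre. Otherwise take any join decomposition. In the latter case $\mathrm{Aut}^0(A)$ preserves both factors, since a transvection between them would have a central multiplier.

For (a), change frame so that $Y_n=A_\Delta$. We have $A_\Delta=(A_\Delta\cap Q)\times(A_\Delta\cap Q')$. These factors are invariant under ψ and ψ′, and $\pi_\Delta$ acts coordinatewise. Apply Lemma 4.1 in $A$, then induction in $Q$ and $Q'$, then Lemma 4.1 in $A_\Delta$.

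For (b), distances and conjugacy lengths are sums over the two factors. Distances are handled by Lemma 4.1 and induction. The second coordinate of $\varphi^n(g)$ is a ψ′-orbit. The first is a ψ-orbit or a regular sequence in the abelian group $Q$. So $\Sigma=\Sigma(\psi)\cup\Sigma(\psi')$ works. ∎

**Lemma 4.3.** *Let $Y,Y'$ be families and $Q_n=P(Y_n)\cap P(Y_n')$. After passing to residue classes, there are $\Theta\subseteq\Gamma$ and strands $x$ in $Y$ and $x'$ in $Y'$ such that*
$$Q_n=x_nA_\Theta x_n^{-1}=x_n'A_\Theta x_n'^{-1}.$$
*Both strands lie in the family $x_nA_{\Theta\cup\operatorname{lk}\Theta}$.*

*Proof.* The groups $Q_n=\varphi^n(Q_0)$ are all parabolic, so their conjugacy class is periodic. We may assume they are all conjugate to $A_\Theta$. Change frame so that $Y_n=A_\Delta$. By (S3), choose $x_0,x_1\in A_\Delta$ with $Q_i=x_iA_\Theta x_i^{-1}$. Then $e=\varphi(x_0)^{-1}x_1$ lies in $A_\Delta$ and satisfies $\varphi_e(A_\Theta)=A_\Theta$. The strand from $x_0$ with step $e$ is as required. Construct $x'$ in the same way. The last assertion follows from (S2). ∎

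The next lemma uses the Charney–Vogtmann scheme: restrict to the star of Θ, then project to its link.

**Lemma 4.4 (Transfer).** *Let $Y,Y'$ be proper families, and let $p,q$ be regular in $Y'$. If $\pi_Yp$ is regular in $Y$, then so is $\pi_Yq$.*

*Proof.* Apply Lemma 4.3 and change frame by $x$. Now $Y_n=A_\Delta$ and $Q_n=A_\Theta$, and φ preserves both groups. Also $Y'_n=x_n'A_{\Delta'}$, where
$$x'_n=a_nb_n\in N:=A_\Theta\times A_{\operatorname{lk}\Theta}.$$
By induction in $A_{\Delta'}$, the sequence $r_n=\pi_\Theta(x_n'^{-1}q_n)$ is regular in $A_\Theta$ in the frame $x'$. Hence $x'_nr_n$ is regular for $\varphi|_N$. By Lemma 4.1, its first coordinate $a_nr_n=\pi_\Theta(q_n)$ is regular for $\varphi|_{A_\Theta}$.

By (S2) and (S3), $\pi_\Delta(Y_n')=A_\Theta v_n$ for some $v_n\in A_{\Delta\cap\operatorname{lk}\Theta}$. Since $\pi_\Theta\pi_\Delta=\pi_\Theta$, we get
$$\pi_\Delta(y)=\pi_\Theta(y)\,v_n\qquad\text{for all }y\in Y_n'.$$
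The sequence $\pi_\Delta p$ is regular in $A_\Delta$ and lies in the invariant subgroup $N\cap A_\Delta$. By (a) for $A_\Delta$, it is regular in that subgroup. By Lemma 4.1, its second coordinate $v$ is regular. The converse direction of Lemma 4.1 now shows that $\pi_\Delta(q_n)=\pi_\Theta(q_n)v_n$ is regular. ∎

## 5. Invariant splittings

A *star splitting* for φ consists of nonempty proper subsets $\Lambda_0,\dots,\Lambda_r$ of Γ with three properties:

* $\Gamma\setminus\Lambda_0$ is the disjoint union of the nonempty sets $\Lambda_i\setminus\Lambda_0$, $i\geq1$;
* each edge of Γ lies in some $\Lambda_i$;
* some representative of the outer class of φ sends each $A_{\Lambda_i}$ to $e_iA_{\Lambda_i}e_i^{-1}$, with $e_i\in A_{\Lambda_0}$.

Then $A$ is the fundamental group of a star of groups with centre $A_{\Lambda_0}$, leaves $A_{\Lambda_i}$ and edge groups $A_{\Lambda_0\cap\Lambda_i}$.

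**Lemma 5.1.** *If Γ is connected and not a join, every $\varphi\in\mathrm{Aut}^0(A)$ has a star splitting.*

*Proof.* Since Γ is not complete, there is an inclusion-minimal set $S$ with $\Gamma\setminus S$ disconnected. It is nonempty. By minimality, every vertex of $S$ has a neighbour in every component of $\Gamma\setminus S$.

Put $\Lambda_0=S\cup\operatorname{lk}S$, which is proper because Γ is not a join. Let $C_1,\dots,C_r$ be the components of $\Gamma\setminus S$ not contained in $\operatorname{lk}S$. Each has at least two vertices. Put $\Lambda_i=S\cup C_i$. The first two properties hold. The third defines a subgroup of $\mathrm{Out}(A)$, so we check it on generators. Inversions are immediate.

Consider a transvection $w\mapsto wx$, so $\operatorname{lk}w\subseteq\operatorname{st}x$. If $w\in S$, then $\operatorname{st}x$ meets every component of $\Gamma\setminus S$, so $x\in S$. If $w\in\operatorname{lk}S$, then $S\subseteq\operatorname{st}x$, so $x\in\Lambda_0$. If $w\in C_i$, then $\operatorname{st}x$ meets $C_i$, so $x\in\Lambda_i$. Thus every $A_{\Lambda_i}$ is preserved.

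Consider a partial conjugation by $x$. It preserves $A_{\Lambda_i}$ whenever $x\in\Lambda_i$, which settles the case $x\in S$. If $x\in\operatorname{lk}S$ and $x\notin C_i$, then $C_i$ is a component of $\Gamma\setminus\operatorname{st}x$. So $A_{\Lambda_i}$ is fixed or conjugated by $x^{\pm1}\in A_{\Lambda_0}$.

Finally let $x\in C_j\setminus\operatorname{lk}S$, and choose $s\in S$ not adjacent to $x$. The component of $s$ in $\Gamma\setminus\operatorname{st}x$ contains all components of $\Gamma\setminus S$ other than $C_j$. It therefore contains $S\setminus\operatorname{st}x$, and it also contains $\operatorname{lk}S\setminus\operatorname{st}x$. Up to an inner automorphism, the partial conjugation fixes this component. It then preserves $A_{\Lambda_j}$ and is the identity on every other $A_{\Lambda_i}$. ∎

**Proposition 5.2.** *Theorem B holds if Γ is not a join and φ has a star splitting.*

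*Proof.* Choose the representative φ given by the splitting. Let $T$ be the Bass–Serre tree, whose vertices are the cosets $gA_{\Lambda_i}$. Adjacent vertices intersect as subsets of $A$, and vertices at distance at least 3 are disjoint. The formula $t(gA_{\Lambda_i})=\varphi(g)e_iA_{\Lambda_i}$ extends the action on $T$ to $M$, preserving the bipartition.

For each vertex $v$, the sequence $Y^v=(t^nv)_n$ is a proper family. The families of adjacent vertices contain a common strand, with step some $e_i$.

**Step 1: chains.** A *chain* is a finite sequence of proper families in which consecutive families contain a common strand. We claim that, after passing to residue classes, any two proper families are joined by a chain.

If $Y$ is proper, then $P(Y_0)$ contains a conjugate of a generator, so it meets some $P(v)$ nontrivially. Lemma 4.3 gives a family sharing strands with both $Y$ and $Y^v$. This family is proper because Γ is not a join. Since $T$ is connected, the claim follows.

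Call a sequence *anchored* if it is regular in a proper family. Call $\beta\in At^{-1}$, and also $x^\beta$, *generic* if no positive power of β normalises a nontrivial proper parabolic subgroup. By (∗), all $M$-conjugates of a parabolic subgroup normalised by such a power are parabolic. So genericity and non-genericity are both preserved on residue classes. If β normalises $gA_\Delta g^{-1}$, then $x^\beta_ngA_\Delta$ is a family. Therefore, on residue classes and up to bounded distance, every regular sequence is anchored or generic.

**Step 2: generic elements.** Call a line $(v_i)_{i\in\mathbb Z}$ in $T$ *$L$-thin*, where $L\geq2$, if $P(v_i)\cap P(v_j)=1$ whenever $|i-j|\ge L$.

A generic β fixes no vertex, so it has an axis $(v_i)$, with $\beta v_i=v_{i+\tau}$ and $\tau\ge2$. The group $\bigcap_iP(v_i)$ equals a finite subintersection, is parabolic, and is normalised by β. Hence it is trivial. By periodicity, the axis is $L$-thin for some $L$.

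*Claim. If $Y$ is a proper family, then $P(Y_0)\cap P(v_i)=1$ for all large $i$.*

Suppose not. Then for all large $j$, the group $P_j=\beta^{-j}P(Y_0)\beta^j$ meets $P(v_i)$ nontrivially for some $i\le-L$ and for some $i\ge2L$. Write $P_j=P(Z_j)$, where $Z_j$ and $Y_0$ are cosets of the same standard subgroup. The vertices of $T$ that meet $Z_j$ span a $P_j$-invariant subtree $T_j$.

A nontrivial element of $P_j\cap P(v_i)$ fixes the segment from $v_i$ to $T_j$. That segment therefore overlaps the axis in length less than $L$. It follows that $T_j$ contains $v_0$ and $v_L$. By convexity, $Z_j$ contains the single point $\pi_{v_0}(v_L)$. Thus $Z_j$ is independent of $j$, so β normalises $P(Y_0)$. This contradiction proves the claim.

**Step 3: proof of (a).** We may assume that $Y$ is proper. If $p$ is anchored, join $Y$ to its family by a chain. Start with a strand in $Y$, which is its own projection, and apply Lemma 4.4 along the chain.

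Suppose $p$ is generic. After a bounded change, $p_n=x_n^\beta g$ with $g\in v_0$, so $p_n\in t^nv_{\tau n}$. By the claim and (S3), there is $I$ such that $\pi_{Y_n}$ is constant on each $t^nv_i$ with $i\ge I$, and hence on their union. So $\pi_Yp$ eventually agrees with the projection of a strand in $Y^{v_I}$. That strand is anchored, and (a) follows.

Consequently, *$d_{Y_n}(p_n,q_n)$ has inherited type for all regular $p,q$ and all proper families $Y$.*

**Step 4: counting hyperplanes.** Let $Z_1,\dots,Z_s$ be standard cosets, with consecutive ones intersecting, and let $g\in Z_1$ and $h\in Z_s$. If each hyperplane crosses at most $m$ of the cosets, then (S1) gives
$$d(g,h)\le\sum_i d_{Z_i}(g,h)\le m\,d(g,h).\tag{1}$$

Let $(v_i)$ be an $L$-thin line. By (S4), each hyperplane crosses at most $L$ of the cosets $t^nv_i$, and these are consecutive. By (S3), the projection to $t^nv_i$ is constant on the union of all $t^nw$ with $v_{i-L}\in[w,v_i]$. The same holds with $v_{i+L}$ in place of $v_{i-L}$. Let $\theta_i(n)$ be the distance between these two constant values. By Step 3, $\theta_i$ has inherited type. Moreover,
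$$\theta_i(n)+\theta_{i+1}(n)\ge1.\tag{2}$$
Indeed, some hyperplane separates $t^nv_{i-1}$ from $t^nv_{i+2}$. It crosses $t^nv_i$ or $t^nv_{i+1}$, and no other $t^nv_j$, so it is counted in (2).

**Step 5: distances.** Pass to residue classes so that each of $p,q$ is anchored or generic and the chains used below exist. If both are anchored, (1) applied to a chain shows that $d(p_n,q_n)$ has inherited type.

Suppose $p_n=x_n^\beta g\in t^nv_{\tau n}$ is generic. If $q$ is also generic, use primes for its data. When the two axes have the same attracting end, Lemma 3.1 applies. In all other cases there is a multiple $I$ of τ such that
$$\pi_{t^nv_i}(q_n)=\pi_{t^nv_i}(t^nv_{i-L})\qquad\text{for all }i\ge I\text{ and all }n.$$
For generic $q$ this holds because the two rays diverge. For anchored $q$, apply the claim of Step 2 to each member of a chain from its family to $Y^{v_0}$. If $q$ is generic, choose $I'$ symmetrically.

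Join $p_n$ to $q_n$ by the cosets $t^nv_{\tau n},\dots,t^nv_I$, then by a fixed chain of families, and then, if $q$ is generic, by $t^nv'_{I'},\dots,t^nv'_{\tau'n}$. The multiplicity $m$ in (1) is bounded independently of $n$. The fixed chain contributes a sequence of inherited type.

For $I\le i\le\tau n-L$, the coset $t^nv_i$ contributes $\theta_i(n)$. The remaining $L$ terms of this ray are independent of $n$, as one sees by translating by $(x_n^\beta)^{-1}$. Since $t^n\beta\in At^{n-1}$, we have $\theta_{i+\tau}(n)=\theta_i(n-1)$. So, up to bounded error, the ray contributes
$$\sum_{j=0}^{n-I/\tau}\theta(j),\qquad\text{where }\theta=\theta_0+\dots+\theta_{\tau-1}.$$
The sequence θ has an inherited type $(\nu,\lambda)$, and $\theta\ge1$ by (2). By (T3), the sum has type $(\nu,\lambda)$ or $(\nu+1,\lambda)$. The other ray is treated in the same way. This proves (b) for distances, with $\Sigma=\Sigma_<$.

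**Step 6: conjugacy classes.** If $g$ fixes a vertex, $\|\varphi^n(g)\|$ has inherited type. Otherwise let $(v_i)$ be its axis, τ its translation length, and $Q=\bigcap_iP(v_i)$. Every $\varphi^n(Q)$ is parabolic, so the conjugacy class of $Q$ is periodic. If $Q\ne1$, then $g$ lies in the normaliser of $Q$, which is a proper parabolic subgroup. The type is again inherited.

If $Q=1$, the axis is $L$-thin for some $L$. Apply (1) to a point $h\in t^nv_0$ and to $\varphi^n(g)^sh\in t^nv_{s\tau}$. Divide by $s$ and let $s\to\infty$. By (S5),
$$\|\varphi^n(g)\|\le\theta_0(n)+\dots+\theta_{\tau-1}(n)\le L\,\|\varphi^n(g)\|.$$
So the type is inherited in this case too. ∎

## 6. Free products

It remains to treat the case where Γ is disconnected and φ has no star splitting.

### 6.1 Reduction to a train track map

Let $H\le A$. Call an $H$-equivariant map $r:A\to A$ *almost locally constant* if $r(g)=r(gs)$ for all but finitely many $H$-orbits of edges $(g,gs)$ of the Cayley graph. This does not depend on the finite generating set.

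**Lemma 6.1.** *Two almost locally constant $H$-equivariant maps $r,r'$ are at bounded distance.*

*Proof.* The function $r(g)^{-1}r'(g)$ descends to the connected quotient of the Cayley graph by $H$. It changes along only finitely many edges, so it takes finitely many values. ∎

If Δ is a union of components of Γ, then $\pi_\Delta$ is such a map for $H=A_\Delta$.

Call a component of Γ *invariant* if φ fixes the conjugacy class of the subgroup it generates. By uniqueness of the Grushko decomposition and (∗), all components with at least two vertices are invariant. By (∗) again, every nonempty clique occurring in a basic sequence, for any power of φ, lies in an invariant component.

To prove (a), we may assume $Y_n=A_\Delta$ with $\emptyset\ne\Delta\ne\Gamma$. We claim that Δ misses some component. Suppose it does not. Each component $\Lambda_i\not\subseteq\Delta$ is then invariant, and $\varphi(A_{\Lambda_i})$ meets $A_\Delta$ nontrivially. By (S3) and malnormality of free factors, $\varphi(A_{\Lambda_i})$ is an $A_\Delta$-conjugate of $A_{\Lambda_i}$. Taking $\Lambda_0=\Delta$ gives a star splitting, a contradiction.

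The components meeting Δ generate the smallest free factor containing $A_\Delta$. This factor is proper and φ-invariant, and $\pi_\Delta$ factors through the projection to it. By induction, we may therefore assume that Δ is a union of components. For the proof of (b), put $\Delta=\emptyset$.

A *free factor system* is the set of conjugacy classes of the nontrivial factors $G_j$ in a decomposition $A=G_1*\dots*G_s*F$ with $F$ free. It is *proper* if it is not $\{[A]\}$. Systems are ordered by inclusion up to conjugacy, and chains have bounded length.

Let $\mathcal F_0$ be the system formed by $A_\Delta$, if it is nontrivial, and the invariant components outside Δ. Enlarge it to a maximal proper φ-periodic system $\mathcal F=\{[G_1],\dots,[G_s]\}$. Replace φ by a power fixing each $[G_j]$.

By Kurosh's theorem, each $G_j$ is a free product of conjugates of members of $\mathcal F_0$ and a free group. Hence $A$ has a new RAAG basis in which each $G_j$ is generated by a union of components. This basis consists of conjugates of the old bases of the members of $\mathcal F_0$, together with isolated vertices. After conjugating it, we may assume that it contains Δ.

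The two word metrics are bi-Lipschitz equivalent. By Lemma 6.1, the two projections to $A_\Delta$ are at bounded distance. We work in the new basis from now on. For (b), this basis is chosen once and for all.

By malnormality, an automorphism that preserves $[G_j]$ and a nontrivial subgroup of $G_j$ preserves $G_j$. This has two consequences.

* On residue classes and up to bounded distance, each of our regular sequences is either a strand or regular in a family of cosets of some $G_j$.
* In (a), we have $A_\Delta\le G_1$, say, and $\varphi(G_1)=G_1$. By induction in $G_1$, it suffices to treat the constant family $G_1$.

We use the following theorem [FM, Theorem 8.24]; see [HM, §4.4] for this formulation, and also [Ly].

**Train track theorem.** *Let $\mathcal F$ be a maximal proper φ-invariant free factor system. There is a cocompact simplicial $A$-tree $X$ with trivial edge stabilisers, whose nontrivial vertex stabilisers are the conjugates of the $G_j$, and a map $f:X\to X$ with $f(ga)=\varphi(g)f(a)$. The map sends vertices to vertices, every iterate is injective on every edge, and the transition matrix on edge orbits is irreducible.*

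Let $\lambda\geq 1$ be the Perron–Frobenius eigenvalue, a weak Perron number. Give $X$ the metric $d_X$ for which $f$ stretches every edge uniformly by λ. If $\lambda=1$, then $f$ is an automorphism of $X$. In general $f$ is a quasi-isometry, since a Lipschitz $\varphi^{-1}$-equivariant map is a coarse inverse. This gives *bounded cancellation*: for some $C$, each $f([a,b])$ lies within distance $C$ of $[f(a),f(b)]$.

Call a vertex *special* if its stabiliser is nontrivial, and let $v_j$ be the vertex fixed by $G_j$. The map $f$ permutes the special vertices. All other points have finite valence.

### 6.2 Weights

Label the edges equivariantly by elements $g(\varepsilon)\in A$. A direction receives the label of its edge. A *turn* is a pair of directions at a point, and its *angle* is the distance in $A$ between their labels. There are finitely many orbits of turns at vertices with angle below any given bound.

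The *weight* $W(\gamma)$ of a nondegenerate segment is the number of edges it traverses, wholly or partly, plus the sum of its interior angles. If ε and ε′ are its first and last edges, then, with uniform constants,
$$W(\gamma)\asymp1+d(g(\varepsilon),g(\varepsilon')).\tag{3}$$
The lower bound is the triangle inequality. For the upper bound, the weight of segments between edge midpoints is $A$-invariant and satisfies the triangle inequality. It is therefore bounded linearly in the word metric.

Fix $o,o'\in X$, and let $\varepsilon,\varepsilon'$ be the first and last edges of a nondegenerate segment $[ho,h'o']$. Extend the segment, if necessary, by the translates of fixed edges containing $o$ and $o'$. Then (3) gives
$$1+d(h,h')\asymp d(h,g(\varepsilon))+W[ho,h'o']+d(g(\varepsilon'),h').\tag{4}$$

A *trajectory* is a sequence $a=(a_n)$ in $X$, defined for large $n$, with $a_{n+1}=f(a_n)$. We identify trajectories that eventually agree. The group $M$ acts on trajectories by $(ga)_n=\varphi^n(g)a_n$ and $(ta)_n=a_{n+1}$. An element of $A$ fixing two distinct trajectories is trivial. A trajectory $z$ of special vertices in the orbit of $v_j$ determines the family $Y_n^z=\{h:hv_j=z_n\}$. Every family of cosets of $G_j$ arises in this way.

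Write $Df$ for the map induced by $f$ on directions.

**Lemma 6.2.** *Let $\xi_{n+1}=Df(\xi_n)$ be directions along a trajectory $z$ of special vertices. Their labels are at bounded distance from a sequence regular in $Y^z$. Consequently, for any turn τ, the angle of $Df^n(\tau)$ has inherited type.*

*Proof.* The $A$-orbit of $\xi_n$ is eventually periodic, say with period $k$. On a residue class write $\xi_n=h_n\xi$, with ξ a fixed direction at $v_j$ and $h_n\in Y^z_n$. If $Df^k(\xi)=e\xi$, then $h_{n+k}=\varphi^k(h_n)e$. This proves the first assertion. The second follows by induction if the base point of τ eventually becomes special. Otherwise the angles are bounded. ∎

**Lemma 6.3.** *Let $a\ne b$ be trajectories.*

1. *For large $n$, the map $Df$ sends the initial direction of $[a_n,b_n]$ to that of $[a_{n+1},b_{n+1}]$.*
2. *If $\lambda>1$, there are finitely many trajectories that subdivide $[a_n,b_n]$, for all large $n$, into pieces $[c_n,c_n']$ of two kinds. An* expanding piece *is the forward image of a nondegenerate subsegment of an edge. A* gap *contains a vertex, has weight at most a constant $W_0=W_0(f)$ for large $n$, and has no trajectory remaining in its interior for all large $n$.*

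*Proof.* The case $\lambda=1$ is clear, so let $\lambda>1$. A turn is *illegal* if an iterate of $Df$ identifies its two directions. A segment without illegal turns is *legal*, and $f$ maps it injectively onto a legal segment.

Write $[a_n,b_n]=\sigma_1\cdots\sigma_s$ with the $\sigma_i$ maximal legal segments. The next segment is obtained by cancelling at the junctions of $f(\sigma_1)\cdots f(\sigma_s)$. So $s$ does not increase, and it decreases if a factor is cancelled entirely. Shift time so that $s$ is constant for $n\ge0$. Then no factor disappears, which proves (1).

There are now nested closed intervals $\sigma_i^n\subseteq\sigma_i$ with
$$[a_n,b_n]=f^n(\sigma_1^n)\cdots f^n(\sigma_s^n).$$
Put $J_i=\bigcap_n\sigma_i^n$. The nondegenerate $J_i$, subdivided at vertices, give the expanding pieces.

Between $f^n(J_i)$ and $f^n(J_{i+1})$ lie two legal segments $\alpha_n$ and $\alpha_n'$ meeting at an illegal turn. They are nondegenerate, because this turn eventually folds. By bounded cancellation, each has length at most $\sum_{l\ge1}C\lambda^{-l}$. Under iteration, a point of $\alpha_n$ other than its outer endpoint moves exponentially far from the image of that endpoint. The same holds for $\alpha'_n$. So no trajectory remains in the interior of $\alpha_n\cup\alpha_n'$.

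It remains to bound the angles. Let $B$ consist of the illegal turns, the turns interior to images of edges, the turns at nonspecial vertices, and the $Df$-images of these last turns. This set is finite modulo $A$. For the illegal turns, this holds because $Df$ is injective on each $A$-orbit of directions. Let $B'$ consist of the turns at vertices whose angle is at most twice the largest angle in $B$.

Consider the turn of $\alpha_n$ at an interior special vertex $u$, with $n$ large. Trace it backwards through $\alpha_{n-1},\alpha_{n-2},\dots$. It does not descend from an interior vertex of $\alpha_0$, since those finitely many vertices have been cancelled. So it is a $Df$-iterate of a turn in $B$.

Now trace it forwards, through the last time $m$ before the image of $u$ leaves the interior of the segments α. Let $u'\in\alpha_m$ be its image at that time. Then $f(u')$ lies on the cancelled segment, so $f(u')=f(u'')$ for an interior point $u''$ of $\alpha'_m$. The point $u''$ is not special, because $f$ is injective on special vertices. Hence the turn of $f(\alpha_m')$ at $f(u')$ is in $B$. The turn of $f(\alpha_m)$ there is the same, or differs from it by the new illegal turn. So it is in $B'$.

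Thus the turn at $u$ lies on a $Df$-orbit segment from $B$ to $B'$. Modulo $A$, the forward orbit of a turn in $B$ is either finite or visits $B'$ only finitely often. So only finitely many orbits of turns lie on such segments. This gives a bound $W_0$ depending only on $f$. ∎

**Lemma 6.4.** *For trajectories $a\ne b$ we have $W[a_n,b_n]\asymp n^\nu\mu^n$, where $\mu\in\Sigma_<\cup\{\lambda\}$ and $\nu<\deg\chi+|\Gamma|$. If $\mu=1$, this type is inherited.*

*Proof.* The labels of the iterates of a direction satisfy $g_{n+1}=\varphi(g_n)e_n$, with $e_n$ in a finite set. By (3) and Lemma 6.3(1),
$$W[a_{n+1},b_{n+1}]\asymp W[a_n,b_n].\tag{5}$$
So it suffices to find the type. If $\lambda=1$, Lemma 6.2 shows that it is inherited.

Let $\lambda>1$, and put $E(n)=\sum_\varepsilon W(f^n\varepsilon)$, summed over representatives of the edge orbits. By (5) and irreducibility, $W(f^n\varepsilon)\asymp E(n)$ for every edge ε. An expanding piece lies in the iterates of one edge and eventually contains the iterates of another. So its weight is also $\asymp E(n)$.

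Let $\omega(m)$ be the sum of the angles of $Df^m(\tau)$, over the turns τ interior to the images of the representative edges. It has inherited type. Each turn at an interior vertex of $f^n\varepsilon$ descends from a unique turn interior to $f(\varepsilon')$, where ε′ is an edge of $f^i\varepsilon$ and $i<n$. Summed over ε, the number of edges of $f^i\varepsilon$ in any given orbit is $\asymp\lambda^i$. Hence
$$E(n)\asymp\sum_{i<n}\lambda^i\bigl(1+\omega(n-1-i)\bigr).$$
By (T3), $E$ has an exponential type satisfying the stated bounds. Gaps have bounded weight. The angles between pieces have inherited type, by Lemmas 6.3(1) and 6.2. Now apply (T1). ∎

Irreducibility will not be used again. The conclusions of Lemmas 6.2–6.4 pass to powers of $f$, so we may again pass to residue classes.

### 6.3 Axes in the space of trajectories

Write $c\in[a,b]$ if $c_n\in[a_n,b_n]$ for all large $n$. If $c\notin[a,b]$, then $c_n\notin[a_n,b_n]$ for all large $n$, by Lemma 6.3(1) applied at $c$. So betweenness among finitely many trajectories can be read in $X$ at any sufficiently large time. In particular,
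$$[a,b]\subseteq[a,c]\cup[c,b].\tag{6}$$
A sequence of trajectories, or of points, is *aligned* if each term lies strictly between its neighbours.

**Lemma 6.5.** *To each $\beta\in At^{-1}$ with no periodic trajectory one can assign a trajectory $y$ with the following properties.*

1. *The orbit $(\beta^jy)_j$ is aligned. For every trajectory $z$, the triple $(z,\beta^jy,\beta^{j+1}y)$ is aligned for all large $j$.*
2. *If $(\beta',y')$ is another such pair and β′ does not commute with β, then $(\beta'^{j+1}y',\beta'^jy',\beta^jy,\beta^{j+1}y)$ is aligned for all large $j$.*

*Proof.* If $\lambda=1$, the trajectories form a copy of $X$ on which β is hyperbolic. Take $y$ on its axis. Then (1) is clear, and (2) follows from Lemma 3.1(2).

Let $\lambda>1$. Define $\delta(a,b)=\lim_n\lambda^{-n}d_X(a_n,b_n)$; the sequence is nonincreasing. This is a 0-hyperbolic pseudometric. Write $a\mapsto\bar a$ for the map to its metric quotient $R$. By Lemma 6.3(2), the interval $[a,b]$ maps onto a geodesic from $\bar a$ to $\bar b$. This map is injective except that it identifies the ends of each of finitely many gaps. So $R$ is an $\mathbb R$-tree. By (6),
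$$y\in[a,b]\ \text{ and }\ \bar y\notin[\bar a,\bar a']\quad\Longrightarrow\quad y\in[a',b].\tag{7}$$
The group $A$ acts isometrically on $R$, and β multiplies distances by $1/\lambda$. Let η be the unique fixed point of β in the completion of $R$.

*Case 1: $\eta\notin R$.* Then η is interior to no segment, so any two nondegenerate segments ending at η share a terminal segment. Hence there is a trajectory $b$ such that β maps $I=[\bar b,\eta]$ into itself. Choose $y\in[b,\beta b]$ with $\bar y$ interior to $[\bar b,\beta\bar b]$.

Applying (7) twice shows that $(z,\beta^jy,\beta^{j+1}y)$ is aligned whenever the projection of $\bar z$ to $I$ lies in $[\bar b,\beta^j\bar b]$. This holds for any fixed $z$ once $j$ is large. It also holds for $z=\beta^{j-1}y$ with $j\ge1$. This proves (1).

*Case 2: $\eta\in R$.* Let $\mathcal N$ be the set of trajectories over η. For $a,b\in\mathcal N$, the interval $[a,b]$ is a finite subset of $\mathcal N$ whose consecutive points bound gaps. Make $\mathcal N$ a connected graph by joining distinct $a,b$ when $[a,b]=\{a,b\}$. By (6), every path from $a$ to $b$ passes through all of $[a,b]$. So the blocks of this graph (its maximal subgraphs that are connected and have no cut vertex) are complete. The incidence graph of points and blocks is a tree $\mathcal B$, and it induces the given betweenness on $\mathcal N$.

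Every block is finite. To see this, let $a,b^1,\dots,b^r$ be distinct points of a block. At a large time $n$, the segments $[a_n,b^i_n]$ have the same first edge and have weight at most $W_0$. So their last edges lie in a set of uniformly bounded size. Two of the points $b^i_n$ cannot lie in one edge, since their trajectories would then have positive δ-distance. Hence $r$ is bounded.

Since β has no periodic trajectory, it is therefore hyperbolic on $\mathcal B$. Choose $y\in\mathcal N$ on its axis. Its orbit is aligned. For any $z$, the interval $[z,y]$ contains only finitely many points of $\mathcal N$, so it misses $\beta^jy$ for large $j$. Since $\beta^jy\in[y,\beta^{j+1}y]$, (6) gives (1).

For (2), let η′ be the fixed point of β′. There are three possibilities.

* Suppose $\eta\ne\eta'$. Choose $J$ so that $[\beta^J\bar y,\eta]$ and $[\beta'^J\bar y',\eta']$ are disjoint. Apply (1) with $z=\beta'^Jy'$, and use (7) to replace $z$ by $\beta'^jy'$. Then argue symmetrically.
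* Suppose $\eta=\eta'\in R$. Both elements are hyperbolic on $\mathcal B$. Their attracting ends differ by Lemma 3.1(2), and (2) follows.
* Suppose $\eta=\eta'\notin R$. The isometry $c=\beta^{-1}\beta'\in A$ fixes η, so it fixes a nondegenerate segment $[\bar a,\bar b]$ of $R$. If $z\in[a,b]$ and $\bar z$ is interior to this segment, then $cz\in[a,b]$ by (7). Hence $cz=z$ for all but finitely many such $z$. So $c=1$, contrary to hypothesis. ∎

### 6.4 End of the proof

Let $x=x^\beta$, and fix a representative of a trajectory $y$. Then $\beta^jy$ is represented by
$$y^j_n=x_nx_{n-j}^{-1}\,y_{n-j}.\tag{8}$$
In particular, for a fixed large $n_0$ we have $y_n^{n-n_0}=x_no$, where $o=x_{n_0}^{-1}y_{n_0}$. If $\beta y=y$, this says that $y_n=x_no$.

So, on residue classes and up to bounded distance, each of our sequences $p$ is of one of two kinds.

* *Attached to a trajectory $y$.* Here $p_no=y_n$ for a fixed point $o\in X$ and all large $n$. If $o$ is special, we also require that $o=v_j$ and that $p$ is regular in $Y^y$.
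* *Escaping.* Here $p=x^\beta$, and β has no periodic trajectory.

Suppose $p$ is escaping and $z$ is any trajectory. By Lemma 6.5, after replacing $y$ by some $\beta^jy$, the sequence $(z,y,\beta y,\beta^2y,\dots)$ is aligned. Choose $n_0$ so that, for all $m\ge n_0$, the points $y_m^0,y_m^1,y_m^2$ are aligned and $[y_m^0,y_m^1]$ contains a vertex. By (8), the triple $y^j_n,y^{j+1}_n,y^{j+2}_n$ is an $A$-translate of $y^0_{n-j},y^1_{n-j},y^2_{n-j}$. Hence, for large $n$, the points
$$z_n,\ y_n^0,\ y_n^1,\ \dots,\ y_n^{n-n_0}=p_no\tag{9}$$
lie in this order on a geodesic.

Call $[y_n,p_no]$ the *tail*. Covering it by the segments $[y_n^j,y_n^{j+2}]$ gives
$$W[y_n,p_no]\asymp\sum_{m=n_0}^nW[y_m^0,y_m^2].\tag{10}$$
By Lemma 6.4, this has a type $(\nu,\mu)$ with $\mu\in\Sigma_<\cup\{\lambda\}$ and $\nu<\deg\chi+|\Gamma|$. Indeed, summation raises the degree only when $\mu=1$, and in that case the summand has inherited type. By (8), the last edge of the tail is the $p_n$-translate of a fixed edge.

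**Proof of (a).** Here $\varphi(G_1)=G_1$, so $z_n=v_1$ is a trajectory. If $p$ is attached to $z$, there is nothing to prove.

Otherwise, let $r(h)$ be the label of the first edge of $[v_1,ho]$, and put $r(h)=h$ if $ho=v_1$. This map is $G_1$-equivariant. It is almost locally constant, because $r(h)\ne r(hs)$ forces $h^{-1}v_1\in[o,so]$. By Lemma 6.1, it is at bounded distance from $\pi_{G_1}$. For large $n$, the element $r(p_n)$ is the label of the first edge of $[z_n,y_n]$; in the escaping case this follows from (9). Lemmas 6.3(1) and 6.2 now show that $\pi_{G_1}p$ is regular in $G_1$.

**Proof of (b) for distances.** If $p$ and $q$ are attached to the same trajectory, their distance has inherited type when the trajectory is special, and is bounded otherwise. If both are escaping and their elements β, β′ commute, apply Lemma 3.1(1).

In every other case, Lemma 6.5 and (9) give trajectories $y\ne y'$ such that $[p_no,q_no']$ consists of $[y_n,y_n']$ together with a tail at each escaping end. The weights of these pieces are given by Lemma 6.4 and (10). The angles between them have inherited type, by Lemmas 6.3(1) and 6.2.

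The two end terms in (4) are bounded, except at an end attached to a special trajectory. There they have inherited type, by Lemma 6.2 and induction. Thus (4) and (T1) give (b), with $\Sigma=\Sigma_<\cup\{\lambda\}$.

**Proof of (b) for conjugacy classes.** If $g$ is elliptic in $X$, the type is inherited. Otherwise let $\ell_n$ be the axis of $\varphi^n(g)$, so that $f(\ell_n)\supseteq\ell_{n+1}$. The sets
$$\{a\in\ell_0: f^i(a)\in\ell_i\text{ for all }i\le n\}$$
are nonempty, closed, nested and $g$-invariant. Since $\ell_0/\langle g\rangle$ is compact, there is a trajectory $y$ with $y_n\in\ell_n$ for all $n$.

Apply (3) to $s$ consecutive fundamental domains of $\ell_n$, divide by $s$, and use (S5). This gives
$$\|\varphi^n(g)\|\asymp W[y_n,(g^2y)_n],$$
and Lemma 6.4 applies.

Together with Proposition 4.2, Lemma 5.1 and Proposition 5.2, this completes the induction. Theorems B and A follow. ∎
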